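\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}

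\begin{document}

\title[Hilbert schemes of singular surfaces]{Hilbert schemes of singular
surfaces, Igusa zeta functions and monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f(x,y,z)=0$ be a surface singularity. This article computes the
generating series for the open part of its punctual Hilbert scheme formed
by the ideals of finite projective dimension. Over a finite field the
series is a plethystic exponential of Igusa's local zeta function of $f$,
with no hypothesis on the singularity or on the characteristic. Over the
complex numbers this determines the Hodge--Deligne polynomials from an
embedded resolution, and the series of Euler characteristics is the eta
quotient $\prod_{j\ge1}\zeta_f(t^j)$, where $\zeta_f$ is the monodromy
zeta function. The result extends G\"ottsche's formula, and it is the
counterpart for surfaces of the theorem of Campillo, Delgado and
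Gusein-Zade on plane curves. Another application is that the dimensions
of these spaces grow at a rate given by the canonical threshold of $f$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ denote an algebraic surface. When $X$ is smooth, the numerical
invariants of its Hilbert schemes of points are given by infinite
products, due to Ellingsrud--Str\o mme \cite{ES} and G\"ottsche \cite{Go}.
In their local form these say that the ideals of colength $n$ in
$\F_q[[x,y]]$ are counted by the coefficient of $t^n$ in
$$\prod_{j\ge 1}(1-q^{j-1}t^j)^{-1}.$$
A basic problem is to find what replaces this product at a singular point.
Formulas have been obtained for quotient singularities, notably for the
Euler characteristics at a rational double point, by
Gyenge--N\'emethi--Szendr\H{o}i \cite{GNS} and Nakajima \cite{Na}. Their
methods depend on the finite group, and no formula of this kind appears
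to be known for a general singularity.

One dimension lower there is an answer for every hypersurface. If $f$
defines a reduced complex plane curve germ, then the Euler
characteristics of the spaces of principal ideals of colength $n$ in its
local ring are the coefficients of the monodromy zeta function
$\zeta_f(t)$. This is the theorem of Campillo, Delgado and Gusein-Zade
\cite{CDG}, in the form given by Oblomkov and Shende \cite{OS}. It raises
the question whether the Hilbert schemes of a surface singularity record
its monodromy in a similar way.

That question is answered here for all hypersurface singularities. On a
curve the principal ideals of finite colength are exactly those of finite
projective dimension, and the latter condition is the one to carry over.
Let $H_n(f)$ be the space of ideals of colength $n$ and finite projective
dimension in the local ring of the surface $f(x,y,z)=0$ at the origin. At
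a smooth point this is the whole punctual Hilbert scheme. In general such
ideals are smooth points of the Hilbert scheme of the surface (see
\cite{Zh}). The main result (Theorem \ref{thm:finite.field}) is the
identity
$$\sum_{n\ge0}|H_n(f)(\F_q)|\,t^n=
\exp\Big(\sum_{r\ge1}\frac1r\,\frac{q^{2r}}{q^r-1}\,
Z_{q^r}(q^{2r}t^r)\Big),$$
where $Z_Q$ is Igusa's zeta function of $f$ at the origin over
$\F_Q((s))$. The surface may be non-isolated or non-reduced. For complex
surfaces it follows (Corollary \ref{cor:monodromy}) that
$$\sum_{n\ge0}\chi(H_n(f))\,t^n=\prod_{j\ge1}\zeta_f(t^j).$$
It should be stressed that the ideals of infinite projective dimension
are not counted, so the full punctual Hilbert scheme is not computed. If
$f$ vanishes to order at least $n$, that scheme in colength $n$ is the one
for affine three-space, and it carries no information about $f$.

The proof regards an ideal of finite projective dimension as the
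intersection of the surface with a Cohen--Macaulay space curve. Random
Hilbert--Burch matrices define a measure on these curves. The new point
is that this single measure gives mass $q^{-2n}$ to each ideal of
colength $n$, \emph{on every surface at once}. Thus the measure can be
identified using a plane and its thickenings, and then evaluated on
$f=0$.

Several of the other ingredients have earlier sources. Counting modules
by random matrices goes back to Friedman and Washington \cite{FW}. The
comparison between points of the Hilbert scheme of the plane and \'etale
algebras over a local field is that of Wood and Yasuda \cite{WY}, who
related it to Bhargava's mass formula \cite{Bh}. The passage from field
extensions to arcs is a variant of Serre's proof of his mass formula
\cite{Se}. The closest work on singular fibres seems to be that of Pagano
\cite{Pa}, who computed motivic integrals for the Hilbert schemes of a
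degenerating surface. For unibranch curves, Hilbert schemes have been
related to Igusa zeta functions by Rossinelli \cite{Ro}.

The material is arranged in five further sections. Section
\ref{sec:matrices} constructs the measure and proves its independence of
the surface (Proposition \ref{prop:volume}). Section \ref{sec:mass}
identifies it on the Hilbert scheme of the plane, which yields a mass
formula that also holds in mixed characteristic (Theorem
\ref{thm:mass}). In Section \ref{sec:finite} this is converted into the
formula above and worked out for cones over plane curves. Complex
surfaces, their Hodge--Deligne polynomials and the monodromy are the
subject of Section \ref{sec:complex}. Finally Section \ref{sec:dimension}
determines $\dim H_n(f)$, and obtains from it a characterization of the
rational double points (Corollary \ref{cor:duval}).

\section{Perfect Ideals and Random Matrices}\label{sec:matrices}

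This section expresses the number of ideals to be counted as an integral
over matrices. Let $\OO$ denote a complete discrete valuation ring with
uniformizer $\varpi$, residue field $k=\F_q$, fraction field $F$ and
valuation $v$. Let $P=\OO[[x,y]]$, with maximal ideal $\m$. For a
non-zero $f\in\m$ put $R=P/(f)$; this is a Gorenstein local ring of
dimension two. Length is denoted by $\ell$.

\begin{defin}
An ideal $J\subset R$ of finite colength is \textsl{perfect} if it has
finite projective dimension over $R$. The number of perfect ideals of
colength $n$ is denoted by $h_n(f)$. In particular $h_0(f)=1$.
\end{defin}

For an $(m+1)\times m$ matrix $A$ over a Noetherian local ring $S$, let
$I(A)$ be the ideal generated by its $m\times m$ minors. The
Hilbert--Burch theorem (\cite{BH}, Theorem 1.4.17) states that if $I(A)$
is a proper ideal of grade at least two, then there is an exact sequence
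$$0\to S^m\xrightarrow{\ A\ }S^{m+1}\to I(A)\to0 ,$$
and that conversely an ideal of grade two with a resolution of this shape
is equal to $I(A)$.

By the Auslander--Buchsbaum formula, the proper perfect ideals of $R$ are
therefore exactly the ideals $I(A)$ of finite colength, where $A$ has
entries in $\m R$. Minimal resolutions are unique. Hence the matrices
which give a fixed ideal all have the same size, and they form one orbit
under $GL_{m+1}(R)\times GL_m(R)$.

\begin{lem}\label{lem:ext}
If $J\subset R$ is perfect of colength $n\ge1$, then $\Hom_R(J,J)=R$ and
$\Ext^1_R(J,J)$ has length $2n$.
\end{lem}

\begin{proof}
Let $N=R/J$. By local duality $\Ext^i(N,R)=0$ for $i<2$, while
$\Ext^2(N,R)$ has length $n$. Thus $\Hom(J,R)=R$, which gives the first
claim, and $\Ext^1(J,R)$ has length $n$. As $J$ has projective dimension
one, there is an exact sequence
$$0\to\Hom(J,N)\to\Ext^1(J,J)\to\Ext^1(J,R)\to\Ext^1(J,N)\to0 .$$
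The resolution of $J$ shows that
$\ell(\Hom(J,N))-\ell(\Ext^1(J,N))=(m+1)n-mn=n$, and the second claim
follows.
\end{proof}

\begin{defin}
Let $\MM_m$ be the set of $(m+1)\times m$ matrices with entries in $\m$,
and let $\MM=\coprod_{m\ge0}\MM_m$. Here $\MM_0$ is one point, for which
$I(A)=P$. Put $u_m=\prod_{i=1}^m(1-q^{-i})$. Define a measure $\mu$ on
$\MM$ by
$$d\mu=\frac{u_1}{u_m\,u_{m+1}}\,dA\quad\text{on }\MM_m,$$
where $dA$ is the Haar measure of total mass one on the group of all
$(m+1)\times m$ matrices over $P$. For $A\in\MM$ let
$$e_f(A)=\ell\big(P/(I(A)+(f))\big)\in\{0,1,2,\dots,\infty\}.$$
\end{defin}

Note that $f$ plays no part in the definition of $\mu$.

\begin{prop}\label{prop:volume}
Let $f\in\m$ be non-zero, and let $J\subset R=P/(f)$ be perfect of
colength $n$. Then $\{A\in\MM\mid I(A)R=J\}$ is open and has measure
$q^{-2n}$.
\end{prop}

\begin{proof}
The case $n=0$ is clear, so let $n\ge1$. Let $\Omega$ be the orbit of
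matrices over $R$ belonging to $J$, say of size $(m+1)\times m$, and fix
$A\in\Omega$. Reduction modulo $f$ takes Haar measure to Haar measure. It
therefore suffices to show that $\Omega$ is open, with Haar measure
$u_mu_{m+1}u_1^{-1}q^{-2n}$.

Consider the $R$--linear map
$$\delta:M_{m+1}(R)\oplus M_m(R)\to M_{(m+1)\times m}(R),\qquad
\delta(U,V)=UA-AV .$$
Its cokernel is $\Ext^1(J,J)$, which has order $q^{2n}$ by Lemma
\ref{lem:ext}. An element of its kernel is a chain map, and it induces
multiplication by some $c\in R$ on $J$. So it has the form $(c+Ah,c+hA)$
for a matrix $h$, and it is congruent to the scalar $c$ modulo $\m$.

Let $S=R/\m^jR$, where $j$ is so large that the following hold.
\begin{enumerate}
\item $\m^jR\subset\m J$.
\item $\m^j$ annihilates the cokernel of $\delta$.
\item Every element of $K=\ker(\delta\otimes S)$ is congruent modulo $\m$
to an element of $\ker\delta$.
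\end{enumerate}
The last condition is achieved by the Artin--Rees lemma.

By (1) and Nakayama's lemma, a matrix congruent modulo $\m^j$ to a member
of $\Omega$ lies in $\Omega$. Thus $\Omega$ is open, and it is the full
preimage of the orbit of $A$ under $GL_{m+1}(S)\times GL_m(S)$. By (2),
$$|K|=|S|^{(m+1)^2+m^2-m(m+1)}\,q^{2n}.$$
The stabilizer of $A$ consists of the invertible pairs in $K$. By (3)
reduction modulo $\m$ maps $K$ onto the scalars, so the stabilizer has
order $u_1|K|$. Since $|GL_m(S)|=u_m|S|^{m^2}$, the measure of $\Omega$ is
$$\frac{u_mu_{m+1}|S|^{(m+1)^2+m^2}}{u_1\,|K|\,|S|^{m(m+1)}}
=\frac{u_mu_{m+1}}{u_1}\,q^{-2n}.\qedhere$$
\end{proof}

If $e_f(A)$ is finite, then $I(A)R$ is perfect of that colength. With the
convention $t^\infty=0$, this gives

\begin{cor}\label{cor:integral}
For every non-zero $f\in\m$,
$$\sum_{n\ge0}h_n(f)\,q^{-2n}t^n=\int_{\MM}t^{e_f(A)}\,d\mu .$$
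\end{cor}

The next lemma says that almost every curve meets the plane $\varpi=0$
properly.

\begin{lem}\label{lem:null}
The set of $A\in\MM$ with $e_\varpi(A)=\infty$ has measure zero.
\end{lem}

\begin{proof}
Let $D=P/(\varpi)=k[[x,y]]$, with maximal ideal $\n$. It must be shown
that almost every $(m+1)\times m$ matrix with entries in $\n$ has rank
$m$ modulo every prime $\q\ne\n$. Observe first that if $c_1,\dots,c_m\in
D$ do not all lie in such a prime $\q$, then the vectors $w$ with entries
in $\n$ and $\sum c_iw_i\in\q$ form a null set. Indeed they form a closed
subgroup of infinite index, because $D/\q$ is an infinite domain.

Now use induction on $m$, the case $m=0$ being trivial. Almost surely the
upper left $m\times(m-1)$ block has rank $m-1$ modulo every $\q\ne\n$.
Let $\Delta$ be the determinant of the upper $m\times m$ block. The
observation, applied to the last column of this block and to $\q=0$,
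shows that $\Delta\ne0$ almost surely. Only finitely many primes
$\q\ne\n$ then contain $\Delta$. Modulo each of them the upper block has
rank exactly $m-1$. The observation, applied to the bottom row, shows that
almost surely this row raises the rank to $m$ at each of these primes.
\end{proof}

\section{The Hilbert Scheme of the Plane and a Mass Formula}\label{sec:mass}

In this section the measure $\mu$ is described in terms of the branches
of a curve. Let $\HH^n$ denote the Hilbert scheme of $n$ points of $\A^2$
over $\Z$. It is smooth, with geometrically irreducible fibres of
dimension $2n$ \cite{Fo}. The following lemma is well known (compare
\cite{KT}, \cite{WY}); a proof is included to cover all characteristics.

\begin{lem}\label{lem:form}
There is a nowhere vanishing relative $2n$--form $\omega$ on $\HH^n$ whose
pullback to the space of ordered $n$--tuples of distinct points
$(x_i,y_i)$ is $\pm\, dx_1\wedge dy_1\wedge\dots\wedge dx_n\wedge dy_n$.
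\end{lem}

\begin{proof}
Let $U\cong\A^{2n}$ be the open set of ideals of the form
$$(x^n+a_1x^{n-1}+\dots+a_n,\ \ y-b_1x^{n-1}-\dots-b_n),$$
and on it let $\omega=da_1\wedge\dots\wedge da_n\wedge
db_1\wedge\dots\wedge db_n$. The Jacobian of the $a_j$ with respect to the
$x_i$ is the Vandermonde determinant up to sign, and so is the Jacobian of
the $y_i$ with respect to the $b_j$. These cancel, so $\omega$ has the
stated pullback.

It follows that the rational form $\omega$ is invariant under the family
of shears $(x,y)\mapsto(x+\lambda y,y)$. Hence it is regular and non-zero
at each geometric point which some shear moves into $U$. This includes
every curvilinear subscheme. A subscheme which is not curvilinear has a
point of multiplicity at least three. The punctual Hilbert scheme of
colength $m$ has dimension $m-1$ in every characteristic (\cite{ES},
\cite{Pr}), so these subschemes have codimension at least two in each
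fibre. As $\HH^n$ is regular, $\omega$ has neither zeros nor poles.
\end{proof}

The form defines a measure $|\omega|$ on $\HH^n(F)$. By \cite{We}, Chapter
2, each fibre of $\HH^n(\OO)\to\HH^n(\OO/\varpi^N)$ has measure $q^{-2nN}$.
Let $\HH^n(\OO)_0$ be the set of $\OO$--points whose closed fibre is
supported at the origin. Its elements are the ideals $I\subset P$ for
which $P/I$ is free of rank $n$ over $\OO$.

Let $n\ge1$. If $e_\varpi(A)=n$, then $P/I(A)$ is Cohen--Macaulay of
dimension one by the Hilbert--Burch theorem, and $\varpi$ is a parameter
for it. Hence $I(A)\in\HH^n(\OO)_0$. The converse part of that theorem
shows that every point of $\HH^n(\OO)_0$ arises in this way.

\begin{prop}\label{prop:pushforward}
The map $A\mapsto I(A)$ from $\{A\in\MM\mid e_\varpi(A)=n\}$ to
$\HH^n(\OO)_0$ carries $\mu$ to $|\omega|$.
\end{prop}

\begin{proof}
Let $I\in\HH^n(\OO)_0$ and $N\ge1$. The image $J$ of $I$ in
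$P/(\varpi^N)$ is perfect of colength $nN$. The point $I(A)$ is congruent
to $I$ modulo $\varpi^N$ exactly when $I(A)$ has image $J$. By Proposition
\ref{prop:volume} with $f=\varpi^N$, these matrices form an open set of
measure $q^{-2nN}$. So the map is continuous, and the two measures agree
on all congruence classes. These classes determine a finite Borel
measure.
\end{proof}

For a finite \'etale $F$--algebra $E$, let $\OO_E$ be its maximal order and
$\p_E$ the radical of $\OO_E$. Let $|d_E|=q^{-v(d_E)}$, where $d_E$ is the
discriminant of $\OO_E$. Haar measure on $E$ is normalized so that $\OO_E$
has mass one. Put
$$\Theta(E)=\int_{\p_E\times\p_E}t^{\,v(N_{E/F}f(a,b))}\,da\,db .$$

\begin{thm}\label{thm:mass}
For every non-zero $f\in\m$,
$$\sum_{n\ge0}h_n(f)\,q^{-2n}t^n=
\exp\Big(\sum_L\frac{|d_L|}{|\Aut(L/F)|}\,\Theta(L)\Big),$$
where $L$ runs over the isomorphism classes of finite separable field
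extensions of $F$.
\end{thm}

\begin{proof}
All series below have non-negative coefficients, so sums and integrals may
be rearranged freely. By Corollary \ref{cor:integral}, Lemma
\ref{lem:null} and Proposition \ref{prop:pushforward}, the left side is
$$1+\sum_{n\ge1}\int_{\HH^n(\OO)_0}t^{\,\ell(P/(I+(f)))}\,|\omega| .$$
The exponent is the valuation of the determinant of $f$ acting on the free
$\OO$--module $P/I$. That is, it equals $v(N_{E/F}f)$ for
$E=(P/I)\otimes_\OO F$.

The points for which $E$ is not \'etale lie on a hypersurface, so they form
a null set. Fix an \'etale algebra $E$ of degree $n$; there are countably
many of these up to isomorphism. Outside a null set, a pair
$(a,b)\in\p_E\times\p_E$ generates $E$ over $F$, and then the order
$\OO[a,b]$ defines a point of $\HH^n(\OO)_0$. Every point whose generic
fibre is isomorphic to $E$ is obtained from exactly $|\Aut(E/F)|$ such
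pairs.

Let $\sigma_1,\dots,\sigma_n$ be the $F$--algebra maps from $E$ to a
separable closure of $F$. Over that field, the map just described sends
$(a,b)$ to the set of points $(\sigma_ia,\sigma_ib)$. Take coordinates on
$E$ from a basis $\beta_1,\dots,\beta_n$ of $\OO_E$. By Lemma
\ref{lem:form}, the pullback of $\omega$ is the coordinate volume form
multiplied by $\pm\det(\sigma_i\beta_j)^2=\pm d_E$. The change of variables
formula now shows that the left side equals
$$\sum_E\frac{|d_E|}{|\Aut(E/F)|}\,\Theta(E),$$
summed over all \'etale algebras, with the zero algebra contributing $1$.

Both $|d_E|$ and $\Theta(E)$ are multiplicative for products of algebras.
If $E=\prod_LL^{m_L}$, then $|\Aut(E/F)|=\prod_Lm_L!\,|\Aut(L/F)|^{m_L}$.
The sum is therefore the stated exponential.
\end{proof}

\begin{rem}
For $f=\varpi$ the ring $R$ is $k[[x,y]]$, and the theorem reduces to the
relation between Bhargava's mass formula and the Hilbert scheme of the
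plane found in \cite{WY}. For $\OO=\Z_p$ and general $f$ it counts the
perfect ideals at a singular point of an arithmetic surface.
\end{rem}

\section{The Product Formula over a Finite Field}\label{sec:finite}

Assume now that $\OO=k[[z]]$, so that $f\in k[[x,y,z]]$. In this case the
sum over field extensions can be replaced by an integral over arcs.

\begin{defin}
For a power $Q$ of $q$, let $\p=s\F_Q[[s]]$. \textsl{Igusa's zeta function}
of $f$ at the origin \cite{Ig} is
$$Z_Q(T)=\int_{\p\times\p\times\p}T^{\,\ord_sf(a,b,c)}\,da\,db\,dc,$$
where $\F_Q[[s]]$ has measure one. For $e\ge1$ the \textsl{contact locus}
$\XX_e\subset\A^{3e}$ is the variety of triples $(a,b,c)$ of polynomials in
$s$, of degree at most $e$ and without constant term, such that
$\ord_sf(a,b,c)=e$.
\end{defin}

The coefficient of $T^e$ in $Z_Q(T)$ is $|\XX_e(\F_Q)|\,Q^{-3(e+1)}$.

\begin{thm}\label{thm:finite.field}
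Let $f\in\F_q[[x,y,z]]$ be any non-zero series without constant term. Then
\begin{align*}
\sum_{n\ge0}h_n(f)\,t^n
&=\exp\Big(\sum_{r\ge1}\frac1r\,\frac{q^{2r}}{q^r-1}\,
Z_{q^r}(q^{2r}t^r)\Big)\\
&=\exp\Big(\sum_{r\ge1}\sum_{e\ge1}
\frac{|\XX_e(\F_{q^r})|}{q^{r(e+1)}(q^r-1)}\,\frac{t^{re}}r\Big).
\end{align*}
\end{thm}

\begin{proof}
Fix $r$ and put $Q=q^r$. An element $c\in\p$ with non-zero derivative $c'$
makes $\F_Q((s))$ into a finite separable extension $L_c$ of $F=k((z))$,
by $z\mapsto c$. It has residue degree $r$, and its different is generated
by $c'$. Thus
$$|d_{L_c}|=Q^{-\ord_sc'},\qquad
\Theta(L_c)=\int_{\p\times\p}t^{\,r\ord_sf(a,b,c)}\,da\,db .$$
Every finite separable extension of residue degree $r$ has this form. The
elements with $c'=0$ form a null set.

Let $\Gamma$ be the group of $k$--automorphisms of $\F_Q[[s]]$. Its elements
are the pairs $(\sigma,\phi)$ with $\sigma\in\mathrm{Gal}(\F_Q/\F_q)$ and
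$\phi\in\p\setminus\p^2$, acting by $c\mapsto c^\sigma(\phi)$. Two elements
of $\p$ give isomorphic extensions exactly when they are in the same
orbit, and the stabilizer of $c$ is $\Aut(L_c/F)$. For fixed $\sigma$ the
map $\phi\mapsto c^\sigma(\phi)$ is analytic, and its derivative has the
constant absolute value $Q^{-\ord_sc'}$. Since $\p\setminus\p^2$ has measure
$(Q-1)/Q^2$, the orbit of $c$ has measure
$$r\cdot\frac{Q-1}{Q^2}\cdot\frac{|d_{L_c}|}{|\Aut(L_c/F)|}.$$
Summing over the orbits, the extensions of residue degree $r$ contribute
$$\frac1r\,\frac{Q^2}{Q-1}\int_{\p}\Theta(L_c)\,dc
=\frac1r\,\frac{Q^2}{Q-1}\,Z_Q(t^r)$$
to the exponent in Theorem \ref{thm:mass}. Replacing $t$ by $q^2t$ gives the
first formula, and the second is a restatement of it.
\end{proof}

It is convenient to write $G_Q(t)=\frac{Q^2}{Q-1}Z_Q(Q^2t)$, so that the
series in the theorem is $\exp\sum_rG_{q^r}(t^r)/r$.

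\begin{exm}
For $f=z$ one finds $G_Q(t)=t/(1-Qt)$. The theorem then gives the product
$\prod_j(1-q^{j-1}t^j)^{-1}$ of the introduction.
\end{exm}

\begin{exm}\label{exm:cone}
Let $f$ be a form of degree $d$ which defines a smooth plane curve $C$, and
let $N_Q=|C(\F_Q)|$. Writing an arc as a power of $s$ times a primitive
vector gives
$$G_Q(t)=\frac{Q^{2d-4}\,t^d}{1-Q^{2d-3}t^d}
\Big(Q^2+Q+1-N_Q+\frac{N_Q(Q-1)Q\,t}{1-Qt}\Big).$$
For $d\ge3$ the cone is not a quotient singularity. For $d=2$ this becomes
$$G_Q(t)=\frac{Qt^2(Q-t)}{(1-Qt)(1-Qt^2)},$$
whence $h_1=0$, $h_2=q^2$, $h_3=q^3-q$ and $h_4=2q^4+q^3-q^2$. The last
value can be confirmed by hand: $q^4-q^2$ of the perfect ideals of
colength four are curvilinear, and the other $q^4+q^3$ have Hilbert
function $(1,2,1)$.
\end{exm}

\section{Complex Surfaces and the Monodromy Zeta Function}\label{sec:complex}

From now on $f\in\C[x,y,z]$ is a non-zero polynomial with $f(0)=0$. The
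first task is to make the perfect ideals into a variety, compatibly with
reduction to finite fields.

Let $B\subset\C$ be a finitely generated ring which contains the
coefficients of $f$, and in which one of them is a unit. Then
$R_B=B[x,y,z]/(f)$ is flat over $B$. Choose a resolution of
$B=R_B/(x,y,z)$ by finite free $R_B$--modules; by flatness it stays exact
after any base change. Tensor it with the universal quotient on the
punctual Hilbert scheme of colength $n$. The result is a complex of vector
bundles whose fibre at an ideal $J$, over a field $K$, computes
$\Tor_*(K,R_K/J)$. The vanishing of $\Tor_3$ is an open condition, and it
is equivalent to $J$ being perfect. Let $H_n(f)$ denote this open
subscheme. The same symbol will be used for the complex variety.

For a complex variety $V$ let $E(V)\in\Z[u,v]$ be its Hodge--Deligne
polynomial, defined with compact supports and with signs, so that its
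value at $u=v=1$ is $\chi(V)$. Put $w=uv$. For a series $g$ without
constant term in $t$, put
$$\Exp g(u,v,t)=\exp\sum_{r\ge1}\frac1r\,g(u^r,v^r,t^r).$$

\begin{prop}\label{prop:hodge}
There is an identity
$$\sum_{n\ge0}E(H_n(f))\,t^n=
\Exp\Big(\sum_{e\ge1}\frac{E(\XX_e)}{w^{e+1}(w-1)}\,t^e\Big).$$
\end{prop}

\begin{proof}
Fix $n$, and enlarge $B$ so that it contains $1/n!$. For each homomorphism
$B\to\F_q$, compare the coefficients of $t^n$ in Theorem
\ref{thm:finite.field}. After clearing denominators this gives a
polynomial relation, with integer coefficients independent of the
homomorphism, among $q$, $|H_n(f)(\F_q)|$ and the numbers
$|\XX_e(\F_{q^r})|$ with $re\le n$.

Newton's identities express $|\XX_e(\F_{q^r})|$ as a universal integral
polynomial in the numbers $|(\Sym^i\XX_e)(\F_q)|$ for $i\le r$. The same
polynomial expresses $E(\XX_e)(u^r,v^r)$ in terms of the
$E(\Sym^i\XX_e)$, because $\sum_iE(\Sym^iV)t^i=\Exp(E(V)t)$ for
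quasi-projective $V$ \cite{Ch}.

The relation therefore says that a certain integral combination of
$B$--schemes has point count zero for every homomorphism from $B$ to a
finite field. By a theorem of Katz \cite{Ka}, such a combination has
Hodge--Deligne polynomial zero. This is the required identity in degree
$n$.
\end{proof}

Let $\pi:Y\to\C^3$ be an embedded resolution of $f$ for which $\pi^{-1}(0)$
is a divisor. Write the divisor of $f\circ\pi$ as $\sum N_iD_i$ and the
relative canonical divisor as $\sum(\nu_i-1)D_i$. For a non-empty set $I$
of indices let
$$D_I^\circ=\pi^{-1}(0)\cap\bigcap_{i\in I}D_i\setminus
\bigcup_{i\notin I}D_i .$$
The formula of Denef and Loeser for the motivic zeta function \cite{DL}
gives
$$\sum_{e\ge1}E(\XX_e)\,w^{-3e}T^e=\sum_I(w-1)^{|I|}E(D_I^\circ)
\prod_{i\in I}\frac{w^{-\nu_i}T^{N_i}}{1-w^{-\nu_i}T^{N_i}} .$$
Setting $T=w^2t$ and dividing by $w(w-1)$ yields the following.

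\begin{thm}\label{thm:resolution}
The series $\sum_{n\ge0}E(H_n(f))\,t^n$ is equal to
$$\Exp\Big(\frac1w\sum_I(w-1)^{|I|-1}E(D_I^\circ)\prod_{i\in I}
\frac{w^{2N_i-\nu_i}t^{N_i}}{1-w^{2N_i-\nu_i}t^{N_i}}\Big).$$
\end{thm}

Let $M$ be the monodromy acting on the cohomology of the Milnor fibre
$\mathcal F$ of $f$ at the origin. A'Campo's formula \cite{AC} states that
$$\zeta_f(t):=\prod_a\det\big(1-tM\mid H^a(\mathcal F)\big)^{(-1)^{a+1}}
=\prod_i(1-t^{N_i})^{-\chi(D_{\{i\}}^\circ)} .$$

\begin{cor}\label{cor:monodromy}
For every non-zero $f\in\C[x,y,z]$ with $f(0)=0$,
$$\sum_{n\ge0}\chi(H_n(f))\,t^n=\prod_{j\ge1}\zeta_f(t^j).$$
\end{cor}

\begin{proof}
The argument of $\Exp$ in Theorem \ref{thm:resolution} has coefficients in
$\Z[u^{\pm1},v^{\pm1}]$, so it may be specialized to $u=v=1$. Only the sets
with $|I|=1$ survive, and they give
$\sum_i\chi(D_{\{i\}}^\circ)\sum_{j\ge1}t^{jN_i}$. Now use
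$\Exp(ct^e)=(1-t^e)^{-c}$ for $c\in\Z$, together with A'Campo's formula.
\end{proof}

In particular the numbers $\chi(H_n(f))$ depend only on the embedded
topological type of the singularity. By M\"obius inversion they determine
$\zeta_f$ in turn.

\begin{exm}
For the cone of Example \ref{exm:cone} over $\C$, the complement of the
curve has Euler characteristic $d^2-3d+3$. Hence
$$\sum_{n\ge0}\chi(H_n(f))\,t^n=\prod_{j\ge1}(1-t^{dj})^{-(d^2-3d+3)}.$$
For $f=x^2+y^3+z^7$ the characteristic polynomial of the monodromy on
$H^2$ is the cyclotomic polynomial $\Phi_{42}$, and the series is
$$\prod_{j\ge1}\frac{(1-t^{6j})(1-t^{14j})(1-t^{21j})}
{(1-t^{2j})(1-t^{3j})(1-t^{7j})(1-t^{42j})}.$$
\end{exm}

The local result also gives a global version of G\"ottsche's formula.

\begin{cor}\label{cor:global}
Let $X$ be a complex quasi-projective surface with isolated hypersurface
singularities, having monodromy zeta functions $\zeta_1,\dots,\zeta_s$. Let
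$X^{[n]}_{\rm perf}$ be the space of subschemes of length $n$ whose ideal is
perfect at every point. Then
$$\sum_{n\ge0}\chi(X^{[n]}_{\rm perf})\,t^n=
\prod_{j\ge1}\Big((1-t^j)^{-\chi(X_{\rm reg})}
\prod_{a=1}^s\zeta_a(t^j)\Big).$$
Up to a power of $t$ this is a quotient of Dedekind eta functions.
\end{cor}

\begin{proof}
A subscheme is the disjoint union of its part on $X_{\rm reg}$ and its
parts at the singular points, so the series is the product of the
corresponding series. The factor for $X_{\rm reg}$ is given by \cite{Go} and
\cite{Ch}. Each other factor depends only on a completed local ring. By
finite determinacy that ring is defined by a polynomial, and Corollary
\ref{cor:monodromy} applies. The last assertion follows from A'Campo's
formula.
\end{proof}

\section{The Dimension of $H_n(f)$}\label{sec:dimension}

The terms of highest degree in Proposition \ref{prop:hodge} cannot cancel,
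and this determines the dimensions of the varieties $H_n(f)$. The empty
variety is given dimension $-\infty$.

\begin{defin}
For a prime divisor $D$ over $\C^3$, let $N_D$ be the order of $f$ along
$D$ and let $\nu_D-1$ be the discrepancy of $D$. The \textsl{canonical
threshold} of $f$ at the origin is $c(f)=\inf_D(\nu_D-1)/N_D$, taken over
the divisors whose centre is the origin.
\end{defin}

\begin{thm}\label{thm:dimension}
Let $\delta_e=\dim\XX_e-e-2$. For $n\ge1$,
$$\dim H_n(f)=\max\{\delta_{e_1}+\dots+\delta_{e_s}\mid
e_1+\dots+e_s=n,\ e_i\ge1\}.$$
Moreover $\sup_n\dim H_n(f)/n=2-c(f)$.
\end{thm}

\begin{proof}
For a non-empty variety $V$, the part of $E(V)$ of highest total degree is a
positive multiple of $w^{\dim V}$. So if $\XX_e$ is non-empty, the Laurent
polynomial $g_e=E(\XX_e)/(w^{e+1}(w-1))$ has as its top part a positive
multiple of $w^{\delta_e}$. By Proposition \ref{prop:hodge}, $E(H_n(f))$ is
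a combination, with positive coefficients, of all the products
$\prod_ag_{e_a}(u^{r_a},v^{r_a})$ with $\sum_ar_ae_a=n$. This proves the
first formula. It follows that the supremum equals $\sup_e\delta_e/e$.

Since $\pi^{-1}(0)$ is a union of components $D_i$, a non-empty $D_I^\circ$
has dimension $3-|I|$. The formula of Denef and Loeser then gives
$$\delta_e=2e+1-\min\sum_{i\in I}k_i\nu_i ,$$
where the minimum is over the $I$ with $D_I^\circ\ne\emptyset$ and the
positive integers $k_i$ with $\sum k_iN_i=e$. It remains to see that $c(f)$
is the infimum of the ratios $(\sum k_i\nu_i-1)/\sum k_iN_i$.

Let $D$ be a divisor with centre the origin, let $k_i$ be the order of $D_i$
along $D$, and let $I=\{i\mid k_i>0\}$. Then $D_I^\circ\ne\emptyset$,
$N_D=\sum k_iN_i$ and $\nu_D\ge\sum k_i\nu_i$. Conversely, dividing the
$k_i$ by a common factor does not increase the ratio. For coprime $k_i$ the
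monomial valuation with these weights along a component of $D_I^\circ$ is a
divisor with centre the origin, and for it both relations are equalities.
\end{proof}

\begin{cor}\label{cor:duval}
Suppose that $f$ has at most an isolated critical point at the origin. Then
$\dim H_n(f)\le n$ for all $n$ if and only if the surface $X=\{f=0\}$ is
smooth or has a rational double point there.
\end{cor}

\begin{proof}
By the theorem, the inequalities hold exactly when $c(f)\ge1$. This says
that the minimal log discrepancy of the pair $(\C^3,X)$ at the origin is at
least one. The surface is normal near the origin, so by inversion of
adjunction \cite{EMY} this number is the minimal log discrepancy of $X$ at
the origin. That is at least one exactly when $X$ is canonical there, and
the canonical surface singularities are the rational double points.
\end{proof}

\end{document}
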